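\documentclass[a4paper,11pt,oneside]{amsart}

\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theoremintro}{Theorem}
\renewcommand{\thetheoremintro}{\Alph{theoremintro}}
\theoremstyle{remark}
\newtheorem{example}[definition]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\ii}{\mathfrak{i}}
\newcommand{\Mt}{\tilde{M}}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
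\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Is}{Is}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\rk}{rk}

\title[Spectral gap and smooth rigid structures]{Spectral gap and Gromov's representation theorem for smooth rigid geometric structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gromov proved that if a non-compact simple Lie group acts on a closed manifold preserving a volume and a real-analytic rigid geometric structure, then the fundamental group has a linear representation whose Zariski closure locally contains the acting group. We prove this for $C^\infty$ structures whenever the action has a spectral gap, hence for all ergodic actions of simple Lie groups with property~(T). More generally, the local Killing fields of a smooth rigid structure extend to the universal cover as soon as it is preserved by an action with spectral gap, or by an exponentially mixing diffeomorphism. The reason is that such dynamics prevent the rank of the Killing equation from dropping at infinite order.
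\end{abstract}

\maketitle

\section{Introduction}

When a large group acts on a closed manifold and preserves a rigid geometric structure, such as an affine connection or a pseudo-Riemannian metric, recurrence forces the structure to have many local symmetries. If these symmetries can be continued along paths, then the fundamental group acts on them, and one obtains a link between the dynamics and the topology of the manifold.

The best known instance of this link is the following result, whose two parts are called the centralizer theorem and the representation theorem.

\begin{theorem}[\cite{Gro}]\label{thmGromov}
Let $G$ be a connected non-compact simple Lie group acting non-trivially on a closed connected manifold $M$, preserving a smooth volume and a rigid geometric structure. Assume that the manifold, the action and the structure are real-analytic. Let $\z$ be the Lie algebra of the Killing fields of the universal cover $\Mt$ that commute with the action of $\g$.
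\begin{enumerate}
\item At almost every $x\in\Mt$, each vector tangent to the orbit of $x$ is the value of an element of $\z$.
\item The Zariski closure of the image of $\pi_1(M)$ in $\GL(\z)$ contains a Lie subgroup locally isomorphic to $G$.
\end{enumerate}
\end{theorem}

Analyticity is used at one point of the proof. Recurrence produces local Killing fields on an open dense subset of $M$, and this works for smooth structures. One then needs these fields to extend to $\Mt$. This is automatic for analytic structures \cite{Nom,Amo,Gro}, and false in general for smooth ones. Whether Theorem~\ref{thmGromov} holds in the $C^\infty$ category is a question that has been open since Gromov's paper. We answer it here for the actions having a spectral gap.

\subsection{Principal results}
From now on, all objects are only assumed to be $C^\infty$. We denote by $M$ a closed connected manifold of dimension $n\geq1$. Rigid geometric structures are recalled in Paragraph~\ref{parDefinitions}.

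\begin{definition}\label{defGap}
An action of a locally compact group $G$ preserving a smooth volume $m$ on $M$ has a \emph{spectral gap} if there are a compact subset $Q\subset G$ and $\eta>0$ such that
\[
\max_{g\in Q}\norm{v\circ g^{-1}-v}_{L^2}\geq\eta\norm{v}_{L^2}
\]
for every $v\in L^2(M,m)$ of zero mean.
\end{definition}

Such an action is ergodic. Conversely, every ergodic action of a group with Kazhdan's property~(T) has a spectral gap. A connected simple Lie group has property~(T) unless it is locally isomorphic to some $\mathrm{SO}(1,p)$ or $\mathrm{SU}(1,p)$, see \cite[\S3.5]{BHV}.

\begin{theoremintro}\label{thmA}
Let $G$ be a connected non-compact simple Lie group acting on $M$, preserving a smooth rigid geometric structure and a smooth volume. If the action has a spectral gap, then both conclusions of Theorem~\ref{thmGromov} hold.

In particular, they hold for every ergodic such action if $G$ is not locally isomorphic to $\mathrm{SO}(1,p)$ or $\mathrm{SU}(1,p)$.
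\end{theoremintro}

The last statement includes the rank one groups $\mathrm{Sp}(1,p)$, $p\geq2$, and $F_4^{-20}$. No superrigidity theorem is used. In fact, the step that replaces analyticity does not depend on the algebraic nature of the group, but only on the speed at which it spreads small balls. We fix a Riemannian metric on $M$, and denote its balls by $B(x,\varepsilon)$.

\begin{definition}\label{defExp}
A group $H$ of diffeomorphisms of $M$ is \emph{exponentially transitive} if it has a subset $S\ni\id$, compact for the $C^\infty$ topology, with the following property. For every non-empty open set $V\subset M$ there is $A>0$ such that, for all $x\in M$ and $0<\varepsilon\leq\frac12$, the set $S^jB(x,\varepsilon)$ meets $V$ for some integer $j\leq A\log(1/\varepsilon)$.
\end{definition}

Actions with spectral gap and exponentially mixing diffeomorphisms give exponentially transitive groups (see Lemma~\ref{lemCriteria}).

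\begin{theoremintro}\label{thmB}
Let $\sigma$ be a smooth rigid geometric structure on $M$ whose automorphism group is exponentially transitive. Then every germ of Killing field of $\sigma$ on $\Mt$ extends to a unique Killing field defined on all of $\Mt$.
\end{theoremintro}

Let $\kk$ be the Lie algebra of the Killing fields of $\Mt$, and $\rho\colon\pi_1(M)\to\GL(\kk)$ be the representation given by deck transformations. The structure is \emph{unimodular} if its local automorphisms preserve a smooth volume. Theorem~\ref{thmB} has the following consequence for groups that need not be Lie groups.

\begin{theoremintro}\label{thmC}
Let $\sigma$ be a smooth unimodular rigid geometric structure on $M$ whose automorphism group is exponentially transitive. If $\rho$ has finite image, then a finite cover of $(M,\sigma)$ is homogeneous and $\Aut(M,\sigma)$ is amenable. Moreover, for any smooth unimodular rigid structure $\sigma$:
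\begin{enumerate}
\item if a locally compact group with property~(T) acts ergodically on $M$ by automorphisms of $\sigma$, then either it preserves a smooth Riemannian metric, or $\rho$ has infinite image;
\item if an automorphism of $\sigma$ is exponentially mixing for the volume, then $\rho$ has infinite image.
\end{enumerate}
\end{theoremintro}

For example, on a closed simply connected manifold, an exponentially mixing volume-preserving diffeomorphism preserves no smooth affine connection.

We do not prove the smooth version of Theorem~\ref{thmGromov} in full generality. Non-ergodic actions, and ergodic actions of $\mathrm{SO}(1,p)$ and $\mathrm{SU}(1,p)$ without spectral gap, are not covered by Theorem~\ref{thmA}.

To our knowledge, the two closest results for general smooth structures are the following. Candel and Quiroga-Barranco prove in \cite{CQ} that the action is topologically engaging on an open dense subset of full measure. An proves in \cite{An} that if the representation theorem fails, then local Killing fields of $\Mt$ fail to extend in a strong sense. Neither result excludes that $M$ is simply connected. We refer to \cite{Fis} for the results obtained in higher rank under assumptions on the dimension or on hyperbolicity.

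Theorem~\ref{thmC} has two analytic predecessors: Gromov's compactness theorem \cite[3.7.A]{Gro}, and the work of Fisher and Zimmer \cite{FZ} on ergodic actions of higher rank lattices. Rigidity at every point is needed in it. Indeed, Bekkara and Zeghib give in \cite{BZ} an ergodic action of $\mathrm{SL}_3(\mathbb{Z})$ on a simply connected manifold, preserving a volume and a structure which is only sub-rigid (see also \cite{BF}).

\subsection{The boundary of the set of maximal rank}\label{parIdea}
We take up an extension problem of the kind solved by Mion-Mouton in \cite{MM} to classify contact partially hyperbolic diffeomorphisms in dimension three. There, recurrence first produces Killing fields on an open dense subset, as in Gromov's theory. To pass to the whole manifold, he selects a component where the differential of the curvature has maximal rank, follows a curve to its boundary, and computes the limit of an invariant distribution along this curve. The limit is degenerate, which shows that there is no boundary (see \cite[\S6.1]{MM}).

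We also consider a set of maximal rank, and the limit of an invariant distribution along curves reaching its boundary. Our distribution is the bundle of jets of Killing fields. Having no explicit local model, we do not try to exclude the boundary. We show instead that the distribution has the same limit on both sides of it. This is not true without a dynamical hypothesis, even if there is an open dense orbit.

\begin{example}\label{exFlat}
Endow $\R^2$ with the rigid structure formed by the foliations of the coordinates $t$ and $x$, the projective structure of $t$, the affine structure of $x$, and the one-form $e^{-1/\abs{t}}dx$. The fields preserving the first three objects are the $(a_0+a_1t+a_2t^2)\partial_t+(b_0+b_1x)\partial_x$. On an open subset of $\{t\neq0\}$, such a field preserves the one-form if and only if $a_0=a_1=0$ and $b_1=-a_2\,\mathrm{sign}(t)$. Together with $(t,x)\mapsto(-t,x)$, these fields make $\{t\neq0\}$ a single orbit of local automorphisms. But the Killing field $t^2\partial_t-x\partial_x$ of $\{t>0\}$ does not extend across $t=0$.
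\end{example}

In this example the one-form vanishes at infinite order. Our main observation is that an exponentially transitive group cannot preserve a non-zero tensor of this kind. The group carries a ball of radius $\varepsilon$ to the region where the tensor is large in $O(\log(1/\varepsilon))$ steps, and each step changes the norm by a bounded factor. We apply this to the maximal minors of the Killing equation, and show that a finite order of vanishing is enough to cross the boundary.

\subsection{Organization of the paper}
Section~\ref{secRigid} recalls the Killing equation and the results of Gromov's theory that we use. In Section~\ref{secRank} we describe the Killing fields on the set $\Omega$ where this equation has maximal rank. We prove in Section~\ref{secOrder} that the rank drops at finite order outside $\Omega$, and we deduce Theorem~\ref{thmB} in Section~\ref{secCrossing}. Theorems~\ref{thmA} and~\ref{thmC} are proved in Section~\ref{secConclusion}.

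\subsection*{Conventions and notations}
A smooth volume is a positive smooth density of total mass one. An action of a locally compact group is a continuous morphism to the diffeomorphism group, endowed with the $C^\infty$ topology. The Lie algebra of a Lie group $G$ is $\g$, and $X^\dagger$ is the vector field induced by $X\in\g$. We write $j^r_x$ for the $r$-jet at $x$. A smooth section is \emph{flat} at $x$ if all its jets vanish at $x$.

\section{Rigid geometric structures}\label{secRigid}

\subsection{Definitions}\label{parDefinitions}
We follow \cite{Gro}, see also \cite{Ben,An}. A \emph{geometric structure} of order $k$ on $M$ is a smooth section $\sigma$ of a bundle $\mathcal{Z}\to M$ associated to the bundle of $k$-frames. Our structures are always of \emph{algebraic type}: the fiber of $\mathcal{Z}$ is a smooth real algebraic variety, on which the group of $k$-jets acts algebraically.

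Local diffeomorphisms act on the sections of $\mathcal{Z}$, and those preserving $\sigma$ are its \emph{local automorphisms}. A \emph{Killing field} is a local vector field whose flow preserves $\sigma$. For $r\geq k$, let $\Is^r(x)$ be the group of $r$-jets of local diffeomorphisms that fix $x$ and $j^{r-k}_x\sigma$. The structure is \emph{rigid} if there is $r_0\geq\max(k,1)$ such that $\Is^{r_0+1}(x)\to\Is^{r_0}(x)$ is injective for every $x$.

Affine connections, projective structures in dimension at least two, pseudo-Riemannian metrics, and conformal structures in dimension at least three are rigid. A rigid structure remains so when one adds a volume to it.

\subsection{The Killing operator}
Let $F$ be the pullback by $\sigma$ of the vertical tangent bundle of $\mathcal{Z}$. For a vector field $X$ of flow $(\varphi^t)$, we set
\[
PX=\frac{d}{dt}\Big|_{t=0}(\varphi^t)^*\sigma.
\]
This defines a linear differential operator $P$ of order $k$ from $TM$ to $F$, whose local solutions are the Killing fields. For $r\geq k$, we consider the morphism of vector bundles
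\[
\Phi_r\colon J^rTM\to J^{r-k}F,\qquad \Phi_r(j^r_xX)=j^{r-k}_x(PX),
\]
and its kernel $N_r(x)$ at $x$. The automorphisms of $\sigma$ act on both bundles, and commute with $\Phi_r$. The projection $\pi\colon J^{r+1}TM\to J^rTM$ sends $N_{r+1}(x)$ into $N_r(x)$.

\begin{lemma}\label{lemFiniteType}
For all $r\geq r_0$ and $x\in M$, the map $\pi\colon N_{r+1}(x)\to N_r(x)$ is injective.
\end{lemma}
\begin{proof}
We use coordinates centered at $x$. An element of $\Ker\pi$ is the jet of a polynomial vector field $X$, homogeneous of degree $r+1$. It belongs to $N_{r+1}(x)$ if and only if $P_xX=0$, where $P_x$ is the part of order $k$ of $P$ with coefficients frozen at $x$.

Assume first that $r=r_0$, and let $(\varphi^t)$ be the flow of such a field. The one-parameter group $j_x^{r_0+1}\varphi^t$ acts on the $(r_0+1-k)$-jets of sections of $\mathcal{Z}$ at $x$. Its generator vanishes at the jet of $\sigma$, because $j^{r_0+1-k}_x(PX)=0$. It is thus contained in $\Is^{r_0+1}(x)$. Since $j^{r_0}_x\varphi^t$ is trivial, rigidity gives $X=0$.

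In general, $P_x$ commutes with partial derivatives. The derivatives of $X$ of order $r-r_0$ therefore vanish by the first case, and $X=0$.
\end{proof}

\subsection{Gromov's theory}
The results of this paragraph hold for smooth structures. They are used in Section~\ref{secConclusion} only.

\begin{theorem}[Gromov, see {\cite[\S1.6 and \S3]{Gro}} and \cite{Ben}]\label{thmTheory}
Let $\sigma$ be a smooth rigid geometric structure on $M$.
\begin{enumerate}
\item $\Aut(M,\sigma)$ is a Lie group for the $C^\infty$ topology, whose Lie algebra is formed by the global Killing fields. An automorphism is determined by its germ at a point.
\item For $x$ in an open dense subset of $M$, the germs of local automorphisms fixing $x$ form a real algebraic group. Its Lie algebra is formed by the germs of Killing fields vanishing at $x$.
\item If $\Aut(M,\sigma)$ has a dense orbit, then the germs of Killing fields span $T_xM$ for $x$ in an open dense subset of $M$.
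\end{enumerate}
\end{theorem}

The next statement is the step where recurrence produces local symmetries.

\begin{theorem}[Gromov, see {\cite[Lemma 1.1 and Theorem 1.3(1)]{An}}]\label{thmLocal}
Let $G$ be a connected non-compact simple Lie group acting on $M$, preserving a smooth rigid geometric structure and a finite Borel measure $m$. There is a $G$-invariant open dense subset of $M$, at $m$-almost every point $x$ of which:
\begin{enumerate}
\item $\{X\in\g\mid X^\dagger(x)=0\}$ is an ideal of $\g$;
\item each vector tangent to the orbit of $x$ is the value of a germ of Killing field that commutes with $X^\dagger$ for all $X\in\g$.
\end{enumerate}
\end{theorem}

We will also need the following case of the Borel density theorem for algebraic quotients.

\begin{theorem}[{\cite[Theorem 1.8]{An}}]\label{thmBorel}
Let $\g$ be a non-compact simple Lie algebra, $G_0$ its connected adjoint group, and $\bar G$ the Zariski closure of $G_0$ in $\GL(\g)$. Let $L$ be a real algebraic group, and let $\bar G\times L$ act algebraically on a real variety $\mathcal V$. If $\mu$ is a finite $G_0$-invariant Borel measure on $\mathcal V/L$, then $\mu$-almost every point is fixed by $G_0$.
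\end{theorem}

\section{Killing fields on the set of maximal rank}\label{secRank}

We fix a smooth rigid structure $\sigma$ on $M$. This section uses no dynamics. Its content is classical, see \cite{Nom,Spe}, but we need a connection defined on all of $M$, so we give the proofs.

By Lemma~\ref{lemFiniteType}, the integers $\min_x\dim N_r(x)$ are non-increasing for $r\geq r_0$. We fix once and for all $r\geq r_0$ for which they have reached their final value $d$, and we set
\[
E=J^rTM,\qquad \Omega=\{x\in M\mid \dim N_r(x)=d\}.
\]
The set $\Omega$ is non-empty and open, since it is the set where $\Phi_r$ has maximal rank. For $x\in\Omega$ we have
\[
d\leq\dim N_{r+2}(x)\leq\dim N_{r+1}(x)\leq\dim N_r(x)=d.
\]
Hence $N_r$, $N_{r+1}$ and $N_{r+2}$ are smooth vector bundles over $\Omega$, and the projections $N_{r+2}\to N_{r+1}\to N_r$ are isomorphisms there.

\subsection{A connection on the bundle of jets}
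The Spencer operator $\delta$ sends a section $\xi$ of a bundle of $(l+1)$-jets to a one-form with values in the bundle of $l$-jets. In local coordinates it reads
\[
(\delta_i\xi)_\alpha=\partial_i\xi_\alpha-\xi_{\alpha+e_i}\qquad(\abs{\alpha}\leq l).
\]
It vanishes on jets of sections, and satisfies $\delta(h\xi)=dh\otimes\pi\xi+h\,\delta\xi$ for every function $h$. We will use the relations
\begin{equation}\label{eqSpencer}
\pi\delta_i=\delta_i\pi,\qquad \delta_i\delta_j=\delta_j\delta_i,\qquad \Phi_l\,\delta_i=\delta_i\,\Phi_{l+1}\quad(l\geq k).
\end{equation}
The first two are read on the formula. In the third one, the difference of the two sides is linear over functions and vanishes on jets of vector fields, so it is zero.

By Lemma~\ref{lemFiniteType}, $\Phi_{r+1}$ is injective on the subbundle $\Ker\pi$ of $J^{r+1}TM$. We choose a smooth bundle map $T\colon J^{r+1-k}F\to\Ker\pi$ such that $T\Phi_{r+1}$ is the identity of $\Ker\pi$. The map $\id-T\Phi_{r+1}$ vanishes on $\Ker\pi$, so it is equal to $s\circ\pi$ for a smooth bundle map $s\colon E\to J^{r+1}TM$. We have $\pi s=\id$, and
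\begin{equation}\label{eqSplitting}
s(\pi\xi)=\xi\quad\text{for all }x\in M\text{ and }\xi\in N_{r+1}(x).
\end{equation}
Therefore
\[
D=\delta\circ s
\]
is a smooth linear connection on $E$, defined over all of $M$. It need not be invariant under the automorphisms.

\begin{lemma}\label{lemParallel}
Over any open subset of $M$, the map $X\mapsto j^rX$ is a bijection from the Killing fields to the $D$-parallel sections $u$ of $E$ such that $\Phi_ru=0$.
\end{lemma}
\begin{proof}
If $X$ is a Killing field, then $s(j^rX)=j^{r+1}X$ by \eqref{eqSplitting}, so $Dj^rX=0$. Conversely, $Du=0$ gives $u_{\alpha+e_i}=\partial_iu_\alpha$ for $\abs{\alpha}<r$. Thus $u$ is the $r$-jet of a vector field $X$, and $\Phi_ru=0$ gives $PX=0$.
\end{proof}

\subsection{The bundle of Killing jets}
We denote by $N$ the subbundle $N_r$ of $E|_\Omega$.

\begin{proposition}\label{propFlat}
The subbundle $N$ is preserved by $D$, and the curvature of $D$ vanishes on $N$.
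\end{proposition}
\begin{proof}
Let $u$ be a local section of $N$, and $u'$, $u''$ its lifts to $N_{r+1}$ and $N_{r+2}$. By \eqref{eqSplitting} we have $D_iu=\delta_iu'$, which lies in $N_r$ by \eqref{eqSpencer}. In the same way $\delta_iu''$ lies in $N_{r+1}$, and it projects to $D_iu$. Hence $s(D_iu)=\delta_iu''$, and $D_jD_iu=\delta_j\delta_iu''$ is symmetric in $i$ and $j$.
\end{proof}

\section{The rank drops at finite order}\label{secOrder}

\subsection{Two sources of exponential transitivity}
A diffeomorphism $f$ preserving a smooth volume $m$ is \emph{exponentially mixing} if there are $C>0$, $\theta\in(0,1)$ and an integer $l$ such that
\[
\abs{\int(\phi\circ f^j)\,\psi\,dm-\int\phi\,dm\int\psi\,dm}\leq C\theta^j\norm{\phi}_{C^l}\norm{\psi}_{C^l}
\]
for all $j\geq0$ and all smooth functions $\phi$ and $\psi$.

\begin{lemma}\label{lemCriteria}
A group of diffeomorphisms of $M$ is exponentially transitive if it contains the image of an action with spectral gap, or an exponentially mixing diffeomorphism.
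\end{lemma}
\begin{proof}
The first case is the concentration argument of Gromov and Milman \cite{GM}. Let $Q$ and $\eta$ be as in Definition~\ref{defGap}, and let $S$ be the image of $Q\cup\{e\}$. For an open set $O$, the function $v=\mathbf{1}_O-m(O)$ satisfies
\[
\norm{v}^2=m(O)(1-m(O))\quad\text{and}\quad\norm{v\circ g^{-1}-v}^2=2\,m(gO\setminus O).
\]
If $O$ is disjoint from a non-empty open set $V$, then $1-m(O)\geq m(V)$, and thus
\[
m(SO)\geq\Big(1+\frac{\eta^2}{2}m(V)\Big)m(O).
\]
There is $c>0$ such that $m(B(x,\varepsilon))\geq c\,\varepsilon^n$ for all $x$ and $\varepsilon\leq\frac12$. If $S^jB(x,\varepsilon)$ is disjoint from $V$, then so are the $S^iB(x,\varepsilon)$ for $i\leq j$, and we get
\[
c\,\varepsilon^n\Big(1+\frac{\eta^2}{2}m(V)\Big)^{j}\leq1.
\]
This bounds $j$ by a multiple of $\log(1/\varepsilon)$ that depends only on $V$.

In the second case we take $S=\{\id,f\}$. We fix a non-zero smooth function $\phi\geq0$ supported in $V$. For some uniform $c>0$, there are smooth functions $\psi\geq0$ supported in $B(x,\varepsilon)$ with $\int\psi\,dm\geq c\,\varepsilon^n$ and $\norm{\psi}_{C^l}\leq c^{-1}\varepsilon^{-l}$. Then $\int(\phi\circ f^j)\psi\,dm>0$ as soon as
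\[
C\theta^j\norm{\phi}_{C^l}<c^2\varepsilon^{n+l}\int\phi\,dm,
\]
and this holds for some $j$ bounded by a multiple of $\log(1/\varepsilon)$.
\end{proof}

\subsection{The maximal minors of the Killing equation}
Let $q=\rk E-d$ be the maximal rank of $\Phi_r$, and let $F'=J^{r-k}F$. We consider the smooth section
\[
\Delta=\Lambda^q\Phi_r\quad\text{of}\quad\Hom(\Lambda^qE,\Lambda^qF').
\]
It is non-zero exactly on $\Omega$, and it is invariant under $\Aut(M,\sigma)$.

\begin{proposition}\label{propOrder}
If $\Aut(M,\sigma)$ is exponentially transitive, then $\Delta$ is flat at no point of $M$. In particular, $\Omega$ is dense.
\end{proposition}
\begin{proof}
We fix continuous norms on the bundles, and take $S$ as in Definition~\ref{defExp}. Since $S$ is compact for the $C^\infty$ topology, its elements and their inverses act on $E$ and $F'$ with bounded norms. By invariance of $\Delta$, there is thus $C\geq1$ such that
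\begin{equation}\label{eqStep}
\abs{\Delta(gy)}\leq C\abs{\Delta(y)}\quad\text{for all }g\in S\text{ and }y\in M.
\end{equation}
Choose $c>0$ such that the open set $V=\{\abs{\Delta}>c\}$ is non-empty, and let $A$ be the constant associated to $V$.

Let $b\in M$ and $\varepsilon\leq\frac12$. There are $y\in B(b,\varepsilon)$, $j\leq A\log(1/\varepsilon)$ and $g\in S^j$ such that $gy\in V$. By \eqref{eqStep} we have $c<C^j\abs{\Delta(y)}$, and therefore
\[
\sup_{B(b,\varepsilon)}\abs{\Delta}\geq c\,\varepsilon^{A\log C}.
\]
By Taylor's formula, the jet of $\Delta$ at $b$ of order $\lfloor A\log C\rfloor$ is non-zero.
\end{proof}

\section{Crossing the boundary}\label{secCrossing}

The goal of this section is to prove the following statement, from which Theorem~\ref{thmB} will follow.

\begin{proposition}\label{propExtension}
If $\Delta$ is flat at no point, then $N$ extends to a smooth subbundle $\bar N$ of $E$ over $M$.
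\end{proposition}

\subsection{Parallel lines with zeros of finite order}
We first treat the case of a line bundle. We will compare its limits on the two sides of the boundary, along a well chosen family of curves.

\begin{lemma}\label{lemLine}
Let $W$ be a vector bundle with a linear connection, and $\omega$ a smooth section of $W$ that is not flat at a point $b$. Assume that the line bundle $\R\omega$ is parallel over the open set $\{\omega\neq0\}$. Then, in a neighbourhood of $b$, this open set is dense and $\R\omega$ extends to a smooth line subbundle of $W$.
\end{lemma}
\begin{proof}
In a local trivialization, some component $\omega_1$ of $\omega$ has a non-zero Taylor series at $b$. Let $l$ be its order. After a linear change of coordinates, we have coordinates $(t,y)\in\R\times\R^{n-1}$ centered at $b$ such that $\partial_t^l\omega_1(b)\neq0$. We choose a box $I\times Y$ around $b$, with $I$ an interval, on which $\partial_t^l\omega_1$ does not vanish.

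For each $y\in Y$, the function $\omega_1(\cdot,y)$ has at most $l$ zeros by Rolle's theorem, and it is flat at none of them. Hence $\omega(\cdot,y)$ has finitely many zeros and is nowhere flat. This property does not depend on the trivialization. It shows that $\{\omega\neq0\}$ is dense in the box.

Choose $t_0\in I$ with $\omega(t_0,0)\neq0$, and shrink $Y$ so that $\omega(t_0,y)\neq0$ for all $y\in Y$. We now trivialize $W$ over $I\times Y$ by parallel transport along the curves $I\times\{y\}$, starting from $t=t_0$. In this trivialization, the line $\R\omega(t,y)$ is independent of $t$ on each interval where $\omega(\cdot,y)$ does not vanish.

Let $t_1$ be a zero of $\omega(\cdot,y)$. Since it has finite order, we can write
\[
\omega(t,y)=(t-t_1)^j\,\tilde\omega(t)
\]
with $\tilde\omega$ continuous and $\tilde\omega(t_1)\neq0$. The line $\R\omega(t,y)$ thus tends to $\R\tilde\omega(t_1)$ from both sides, so it is the same on both sides of $t_1$. It follows that $\omega(t,y)\in\R\omega(t_0,y)$ on the whole box. The smooth non-vanishing section $(t,y)\mapsto\omega(t_0,y)$ spans the required line subbundle.
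\end{proof}

\subsection{Extension of the bundle of Killing jets}
\begin{proof}[Proof of Proposition~\ref{propExtension}]
Let $N^\circ\subset E^*|_\Omega$ be the annihilator of $N$, which has rank $q$. We endow $W=\Lambda^qE^*$ with the connection induced by $D$. By Proposition~\ref{propFlat}, the line subbundle $\Lambda^qN^\circ$ of $W|_\Omega$ is parallel.

Let $b\in M$. Since $\Delta$ is not flat at $b$, there is a local section $\lambda$ of $(\Lambda^qF')^*$ such that the section $\omega=\lambda\circ\Delta$ of $W$ is not flat at $b$. Outside $\Omega$ we have $\omega=0$. At a point $x\in\Omega$, the map $\Delta(x)$ factors through $\Lambda^q(E_x/N_x)$, so that $\omega(x)\in\Lambda^qN_x^\circ$. Hence $\R\omega=\Lambda^qN^\circ$ on $\{\omega\neq0\}$, and this line bundle is parallel.

Lemma~\ref{lemLine} gives a smooth line subbundle $\mathcal L$ of $W$ near $b$, equal to $\Lambda^qN^\circ$ on a dense open set. The Pl\"ucker embedding identifies the Grassmannian of subspaces of codimension $q$ of $E_x$ with a closed submanifold of the projective space of $W_x$. Thus $\mathcal L$ is the image of a smooth subbundle of $E$ defined near $b$. By continuity, this subbundle coincides with $N$ at all the points of $\Omega$ near $b$.

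Since $\Omega$ is dense, these local extensions agree where they overlap. They define $\bar N$.
\end{proof}

\subsection{Proof of Theorem \ref{thmB}}
By Propositions~\ref{propOrder} and~\ref{propExtension}, $\Omega$ is dense and $N$ extends to a smooth subbundle $\bar N$ of $E$. Over $\Omega$, we know from Proposition~\ref{propFlat} that $\bar N$ is preserved by $D$ and that the curvature of $D$ vanishes on it. We also have $\Phi_r(\bar N)=0$ there. These three properties hold over $M$ by continuity.

By Lemma~\ref{lemParallel}, every local parallel section of $\bar N$ is the jet of a Killing field. Conversely, let $X$ be a local Killing field. Then $j^rX$ is parallel, and it lies in $N$ over the dense set $\Omega$, so it lies in $\bar N$ everywhere.

The local Killing fields are thus identified with the local parallel sections of the flat vector bundle $(\bar N,D)$. The pullback of this bundle to the simply connected manifold $\Mt$ has trivial holonomy. Each germ of parallel section therefore extends to a unique global one, which proves Theorem~\ref{thmB}.\qed

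\section{Conclusion}\label{secConclusion}

\subsection{Proof of Theorem \ref{thmA}}
Once Theorem~\ref{thmB} is known, we can follow Gromov's argument. By Lemma~\ref{lemCriteria}, the automorphism group is exponentially transitive, so Theorem~\ref{thmB} applies.

\subsubsection{The centralizer}
The action is ergodic, so the invariant open set of Theorem~\ref{thmLocal} has full measure. The set of fixed points of $G$ is closed, and differs from $M$ by ergodicity. Its complement is thus a non-empty invariant open set, and has full measure too. Since $\g$ is simple, Theorem~\ref{thmLocal} gives, for almost every $x\in\Mt$:
\begin{equation}\label{eqFree}
X^\dagger(x)\neq0\quad\text{for all }X\in\g\setminus\{0\}.
\end{equation}
It also shows that, for almost every $x$, each vector $X^\dagger(x)$ is the value of a germ of Killing field $Y$ commuting with the action of $\g$.

By Theorem~\ref{thmB}, $Y$ extends to $\Mt$. For $X'\in\g$, the Killing field $[Y,X'^\dagger]$ vanishes near $x$, hence everywhere by uniqueness of the extension. Thus $Y\in\z$, which is the first conclusion.

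\subsubsection{The representation}
The universal cover $\tilde G$ of $G$ acts on $\Mt$. This action commutes with $\pi_1(M)$ and fixes each element of $\z$. The group $\pi_1(M)$ preserves $\z$, and we denote by $L$ the Zariski closure of its image in $\GL(\z)$. For $x\in\Mt$, we consider the subspace
\[
R_x=\{(X,Y)\in\g\oplus\z\mid X^\dagger(x)=Y(x)\}.
\]
The map $x\mapsto R_x$ is Borel, with values in the union $\Gr$ of the Grassmannians of $\g\oplus\z$. For $g\in\tilde G$ and $\gamma\in\pi_1(M)$, it satisfies
\[
R_{gx}=(\Ad g,\id)R_x\quad\text{and}\quad R_{\gamma x}=(\id,\rho(\gamma))R_x.
\]
It induces a $G$-equivariant Borel map from $M$ to $\Gr/L$, and we apply Theorem~\ref{thmBorel} to the image of the volume. We obtain a point $x\in\Mt$ that satisfies \eqref{eqFree} and the first conclusion, and such that the class of $R_x$ in $\Gr/L$ is fixed by $G_0=\Ad G$.

Let $J$ be the stabilizer of $R_x$ in $\bar G\times L$. Its projection to $\bar G$ contains $G_0$, so its Lie algebra $\mathfrak j$ surjects onto $\g$.

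We claim that its projection to $L$ is injective. Let $(a,\id)\in J$ and $X\in\g$. By the first conclusion, there is $Y\in\z$ with $(X,Y)\in R_x$. Then $(aX,Y)\in R_x$, so that $(aX-X)^\dagger(x)=0$. By \eqref{eqFree} we get $aX=X$, which proves the claim.

Thus $\mathfrak j$ embeds in the Lie algebra of $L$. By Levi's theorem, $\mathfrak j$ contains a subalgebra isomorphic to $\g$. This is the second conclusion, and Theorem~\ref{thmA} is proved.\qed

\subsection{Proof of Theorem \ref{thmC}}
The argument is close in spirit to Gromov's compactness theorem. We assume that $\Aut(M,\sigma)$ is exponentially transitive and that $\rho$ has finite image. Let $M'$ be the finite cover of $M$ associated to $\Ker\rho$, and $\Gamma$ its group of deck transformations.

The elements of $\kk$ descend to $M'$, and by Theorem~\ref{thmB} every germ of Killing field of $M'$ belongs to one of them. We identify $\kk$ with the Lie algebra of $K=\Aut(M',\sigma)$. We denote by $K_x$ the stabilizer of $x\in M'$, and by $\ii_x\subset\kk$ its Lie algebra.

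A lift to $\Mt$ of an automorphism of $M$ normalizes $\pi_1(M)$ and acts on $\kk$, so it normalizes $\Ker\rho$. Every automorphism of $M$ therefore lifts to $M'$. Hence $\Aut(M,\sigma)$ is the quotient by $\Gamma$ of the normalizer of $\Gamma$ in $K$.

\subsubsection{Homogeneity}
Let $m$ be the invariant volume, lifted to $M'$. For $x\in M'$, let $\nu(x)$ be the quadratic form on $\Lambda^n\kk$ obtained by evaluating at $x$ and applying the square of the density $m_x$. The map $\nu$ is smooth and $K$-equivariant. We have $\nu(x)\neq0$ exactly when $\kk$ spans $T_xM'$. In that case $\nu(x)$ determines $\ii_x$, which is the set of $Y\in\kk$ such that $\nu(x)$ vanishes on $Y\wedge\Lambda^{n-1}\kk$.

Let $\mathcal W$ be the vector space spanned by $\nu(M')$. The group $K$ preserves the compact spanning set $\nu(M')$, so its image in $\GL(\mathcal W)$ is relatively compact. It thus preserves a Euclidean norm on $\mathcal W$, and the smooth function $\abs{\nu}^2$ is $K$-invariant.

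By exponential transitivity and Baire's theorem, $\Aut(M,\sigma)$ has a dense orbit. Theorem~\ref{thmTheory}(3) then shows that $\kk$ spans the tangent space on a dense subset of $M'$. Therefore $\abs{\nu}^2$ has zero differential, and it is a non-zero constant. So $\kk$ spans the tangent space everywhere, and the identity component $K^0$ acts transitively on $M'$.

\subsubsection{Amenability}
Let $x$ be as in Theorem~\ref{thmTheory}(2). The group $K_x$ embeds in the real algebraic group of germs of automorphisms fixing $x$. Its identity component $K_x^0$ is sent onto the identity component of this group, because germs of Killing fields are global. Hence $K_x$ has finitely many components. By transitivity, this holds for every $x\in M'$, and $K=K^0K_x$ has finitely many components too.

Assume that $K$ has a connected Lie subgroup $H$ whose Lie algebra is simple and non-compact. Every continuous morphism from $H$ to a compact Lie group is trivial. In particular $H$ acts trivially on $\mathcal W$, so it normalizes $\ii_x$ for every $x$.

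Let $K'$ be the normalizer of $\ii_x$ in $K$. The quotient $K'/K_x$ is closed in $K/K_x=M'$, hence compact, and $K_x/K_x^0$ is finite. So $K'/K_x^0$ is a compact Lie group, and $H\subset K_x^0$. As this holds for every $x$, the group $H$ acts trivially on $M'$, which is absurd.

The Levi factor of $K^0$ is therefore compact. It follows that $K$ is amenable, and so is $\Aut(M,\sigma)$. This proves the first part of Theorem~\ref{thmC}.

\subsubsection{The two applications}
In both cases, $\Aut(M,\sigma)$ is exponentially transitive by Lemma~\ref{lemCriteria}. We assume that $\rho$ has finite image, and keep the above notations.

In case (1), the closure of the image of the group in $\Aut(M,\sigma)$ has property~(T) and is amenable. It is thus compact, see \cite[\S1.1 and \S1.3]{BHV}, and preserves a smooth Riemannian metric.

In case (2), let $f$ be the exponentially mixing automorphism. Since $f\times f$ is ergodic, every continuous $f\times f$-invariant function on $M\times M$ is constant. The map $\nu$ induces a continuous map $\bar\nu\colon M\to\mathcal W/\Gamma$, which intertwines $f$ with an isometry. The distance between $\bar\nu(x)$ and $\bar\nu(y)$ is therefore constant, hence zero. As $\Gamma$ is finite and $M'$ is connected, $\nu$ is constant.

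Consequently $\ii_x$ does not depend on $x$, and is thus trivial. Then $K_x$ is finite, $K$ is compact, and $f$ preserves a Riemannian metric. The associated distance is a non-constant $f\times f$-invariant function. This contradiction ends the proof of Theorem~\ref{thmC}.\qed

\begin{thebibliography}{BHV08}

\bibitem[Amo79]{Amo} A.~M. Amores, \emph{Vector fields of a finite type $G$-structure}, J. Differential Geom. \textbf{14} (1979), 1--6.

\bibitem[An12]{An} J.~An, \emph{Rigid geometric structures, isometric actions, and algebraic quotients}, Geom. Dedicata \textbf{157} (2012), 153--185. The numbering used here is that of arXiv:1005.1423.

\bibitem[Ben97]{Ben} Y.~Benoist, \emph{Orbites des structures rigides (d'apr\`es M. Gromov)}, in Integrable systems and foliations (Montpellier, 1995), Progr. Math. \textbf{145}, Birkh\"auser, 1997, 1--17.

\bibitem[BF05]{BF} E.~J. Benveniste and D.~Fisher, \emph{Nonexistence of invariant rigid structures and invariant almost rigid structures}, Comm. Anal. Geom. \textbf{13} (2005), 89--111.

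\bibitem[BHV08]{BHV} B.~Bekka, P.~de la Harpe and A.~Valette, \emph{Kazhdan's property (T)}, Cambridge University Press, 2008.

\bibitem[BZ11]{BZ} S.~Bekkara and A.~Zeghib, \emph{Singular Riemannian metrics, sub-rigidity vs rigidity}, arXiv:1104.3657.

\bibitem[CQ12]{CQ} A.~Candel and R.~Quiroga-Barranco, \emph{Connection preserving actions are topologically engaging}, arXiv:1201.2194.

\bibitem[Fis11]{Fis} D.~Fisher, \emph{Groups acting on manifolds: around the Zimmer program}, in Geometry, rigidity, and group actions, University of Chicago Press, 2011; arXiv:0809.4849.

\bibitem[FZ02]{FZ} D.~Fisher and R.~J. Zimmer, \emph{Geometric lattice actions, entropy and fundamental groups}, Comment. Math. Helv. \textbf{77} (2002), 326--338.

\bibitem[GM83]{GM} M.~Gromov and V.~D. Milman, \emph{A topological application of the isoperimetric inequality}, Amer. J. Math. \textbf{105} (1983), 843--854.

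\bibitem[Gro88]{Gro} M.~Gromov, \emph{Rigid transformations groups}, in G\'eom\'etrie diff\'erentielle (Paris, 1986), Travaux en Cours \textbf{33}, Hermann, 1988, 65--139.

\bibitem[MM20]{MM} M.~Mion-Mouton, \emph{Partially hyperbolic diffeomorphisms and Lagrangian contact structures}, arXiv:2002.10720.

\bibitem[Nom60]{Nom} K.~Nomizu, \emph{On local and global existence of Killing vector fields}, Ann. of Math. \textbf{72} (1960), 105--120.

\bibitem[Spe69]{Spe} D.~C. Spencer, \emph{Overdetermined systems of linear partial differential equations}, Bull. Amer. Math. Soc. \textbf{75} (1969), 179--239.

\end{thebibliography}

\end{document}
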